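\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\sW}{\mathsf W}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
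\newcommand{\ang}[1]{\left\langle#1\right\rangle}

\begin{document}
\title{Sharp Nonperiodic Ground States for Finite-Range Lattice Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a nearest-neighbor model on $\Z^2$ whose unique ground state is nonperiodic and is unchanged by every sufficiently small short-range perturbation. The perturbation may involve arbitrarily many bodies and may have infinite range, subject to a decay condition that we show to be optimal. As consequences: (i) one finite-range nonperiodic model satisfies Mi\k{e}kisz's strict boundary condition for all patterns, which settles the zero-temperature stability problem for lattice quasicrystals, and (ii) the analogue of Contreras' theorem, that ground states are generically periodic, fails on every nontrivial full shift over $\Z^d$ with $d\ge2$. The proof shows that the convex set of invariant measures is sharp, in the sense of Bui, Burachik, Nurminski and Tam, in the direction of the energy. Sharpness comes from an aperiodic tile set whose supertiles of order four all contain exactly the same tiles.
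\end{abstract}

\section{Introduction}\label{intro}

Let $\A$ be a finite alphabet with at least two letters, and let $\M$ be the convex set of translation-invariant probability measures on $\Omega:=\A^{\Z^d}$. Given a continuous function $h:\Omega\to\R$, the energy per site, we study the linear problem
\begin{equation}\label{P}\tag{P}
\min_{\mu\in\M}\ \mu(h),\qquad\text{where }\mu(h):=\int h\,d\mu .
\end{equation}
Its solutions are the \emph{ground states} of $h$. If $d=1$ and $h$ has finite range, some ground state is periodic \cite{RS}. For $d=2$, Radin \cite{Radin} observed that counting the mismatches of an aperiodic tile set \cite{Berger,Robinson} gives a finite-range energy with no periodic ground state. This is the basic lattice model of a quasicrystal. However, the model built on Robinson's tiles is destroyed by arbitrarily small chemical potentials \cite{MR}. This leads to the following problem, studied by Mi\k{e}kisz \cite{M97,M99}:
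\begin{quote}
\emph{Is there a finite-range energy whose unique ground state is nonperiodic and, for every $r$, survives all sufficiently small perturbations of range $r$?}
\end{quote}
The closest earlier result is in \cite{M97}, where a nonperiodic model is constructed that is stable against small perturbations of two-body potentials. In \cite{M97,M99}, stability is also characterized by a \emph{strict boundary condition} on the fluctuations of pattern counts. To our knowledge, no finite-range nonperiodic model was known to satisfy this condition for all patterns. One-dimensional models of infinite range are considered in \cite{GM}. The tilings of \cite{DRS,GS} are robust against sparse \emph{random} errors, whereas a competitor in \eqref{P} may place its errors wherever they are most profitable.

The same obstacle appears in ergodic optimization. Contreras \cite{Contreras} proved that, for an expanding map such as the one-sided full shift, the Lipschitz functions optimized by a periodic orbit contain an open dense set. A natural candidate for a counterexample over $\Z^2$ is the mismatch energy of an aperiodic tile set. Gonschorowski, Quas and Siefken \cite{GQS} showed that Robinson's tilings are not stable under small Lipschitz perturbations of this energy.

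This paper has three goals: (i) to answer the question above affirmatively, for every $d\ge2$ and every alphabet, (ii) to treat all ranges at once, which rules out Contreras' theorem over $\Z^d$, and (iii) to find the exact dependence of the admissible perturbations on their range. Namely, we construct a finite-range $h$, a nonperiodic $\nu\in\M$ and $\alpha>0$ such that $\nu$ is the only ground state of $h+\sum_k g_k$ whenever $g_k$ has range $r_k$ and
\begin{equation}\label{small}
\sum_k r_k^{\,d}\,\norm{g_k}_\infty<\alpha
\end{equation}
(Theorems~\ref{T:nn} and \ref{T:gen}). The weight $r^d$ cannot be replaced by $o(r^d)$, even for a periodic crystal (Proposition~\ref{optimal}).

Our notion of sharpness comes from the work of Bui, Burachik, Nurminski and Tam \cite{BBNT} on solving a linear problem by a single projection. They call a convex set \emph{sharp} with respect to a direction if the normal cones at all non-optimal points stay a fixed distance away from that direction. Polyhedra are always sharp, and the point of \cite{BBNT} is that this one property lets other sets, also in infinite dimensions, behave like polyhedra. It appears here in three forms.
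\begin{itemize}
\item \emph{Dual form.} For $\M$, the separation of normal cones is exactly the stability of the ground state.
\item \emph{Metric form.} Sharpness is equivalent to a linear error bound (Proposition~\ref{char}). Here the bound says that pattern frequencies deviate by at most a constant times the density of mismatches.
\item \emph{Polyhedral form.} For $d\ge2$, the finite-dimensional marginals of $\M$ need not form a polytope \cite{WN}. They still inherit sharpness from any enclosing polytope with the same optimal vertex. In our tilings, each pattern frequency is forced by \emph{finitely many exact} linear identities (Section~\ref{towers}).
\end{itemize}
Most of the work lies in building such tilings. Self-simulating tiles that know their coordinates are due to Durand, Romashchenko and Shen \cite{DRS}, following G\'acs \cite{Gacs}. We also borrow the long code of \cite{BGS} and the familiar device of sending a bit together with its complement. The new ingredient is a self-simulation in which four substitution steps erase all information from the tile counts (Theorem~\ref{balance}).

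Section~\ref{pre} fixes notation. Section~\ref{sharp} characterizes sharp ground states and gives a sufficient condition for sharpness. Section~\ref{main} constructs the tile set and proves the main results. Section~\ref{concl} collects some open questions.

\section{Preliminaries}\label{pre}

Intervals such as $[0,r)$ are intervals of integers, and $[\![\,\cdot\,]\!]$ equals $1$ if the enclosed statement is true and $0$ otherwise. We assume $0,1\in\A$. The shifts act on $\Omega$ by $(S^zx)_y:=x_{y+z}$. A configuration is \emph{periodic} if its orbit is finite, and a measure is \emph{nonperiodic} if its support contains no periodic configuration. Since $\M$ is weak$^*$ compact, every continuous function has a ground state. For a finite set $\Lambda\subset\Z^d$, we denote by $\partial\Lambda$ the set of nearest-neighbor pairs with exactly one site in $\Lambda$. Note that
\begin{equation}\label{bd}
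|\Lambda\,\triangle\,(\Lambda+z)|\le\norm{z}_1|\partial\Lambda| .
\end{equation}

\begin{definition}\label{def:norm}
Let $\C_r$ be the space of real functions on $\Omega$ that depend only on the coordinates in $[0,r)^d$. A function has \emph{range $r$} if it is a translate of an element of $\C_r$, and it is \emph{local} if it has some finite range. We denote by $\E$ the space of functions $g$ for which
\[
\norm g:=\inf\Big\{\sum_k r_k^{\,d}\norm{g_k}_\infty\;:\;g=\sum_kg_k,\ \ g_k\text{ has range }r_k\Big\}
\]
is finite. This is a norm, and $\norm g_\infty\le\norm g$.
\end{definition}

For instance, $\E$ contains the energies of pair interactions that decay like $\norm z^{-s}$ with $s>2d$. It also contains the functions used in ergodic optimization.

\begin{fact}\label{lip}
Fix $\vartheta\in(0,1)$ and give $\Omega$ the metric $\vartheta^{\min\{\norm z_\infty:\,x_z\ne y_z\}}$. The space of Lipschitz functions, with the norm $\norm g_\infty+\operatorname{Lip}(g)$, embeds continuously in $\E$.
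\end{fact}
\begin{proof}
Let $g^{(k)}(x)$ be the value of $g$ at the configuration equal to $x$ on $[-k,k]^d$ and to $0$ elsewhere. Then $g^{(k)}\to g$ uniformly, and $g^{(k)}-g^{(k-1)}$ has range $2k+1$ and is bounded by $\operatorname{Lip}(g)\vartheta^k$. Hence $\norm g\le\norm g_\infty+\operatorname{Lip}(g)\sum_{k\ge1}(2k+1)^d\vartheta^k$.
\end{proof}

\begin{definition}
A \emph{tile set} is a finite set $T$ together with a rule saying which ordered pairs of tiles \emph{match} horizontally and which match vertically. A pattern of tiles on a subset of $\Z^2$ is \emph{legal} if all its adjacent pairs match. The \emph{mismatch energy} $h_T(x)\in\{0,1,2\}$ of $x\in T^{\Z^2}$ counts the mismatches between the tile at the origin and its east and north neighbors.
\end{definition}

\section{Sharp ground states and their characterizations}\label{sharp}

\subsection{Definition and examples}

The normal cone of $\M$ at $\mu\in\M$ is
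\[
N_\M(\mu):=\{g\in\E:\ \mu'(g)\le\mu(g)\text{ for all }\mu'\in\M\}.
\]
Thus $\mu$ is a ground state of $h\in\E$ if and only if $-h\in N_\M(\mu)$. The next definition is \cite[Definition~3.2]{BBNT}, with $\E$ in place of a Hilbert space and without normalizing the direction.

\begin{definition}\label{def:sharp}
Let $h\in\E$ and $\alpha>0$. The set $\M$ is \emph{$\alpha$-sharp with respect to $-h$} if
\[
\operatorname{dist}\big(-h,N_\M(\mu)\big)\ge\alpha\quad\text{for every }\mu\in\M\text{ with }-h\notin N_\M(\mu).
\]
If in addition $h$ has only one ground state $\nu$, we call $\nu$ an \emph{$\alpha$-sharp ground state} of $h$.
\end{definition}

\begin{example}\label{crystal}
Let $h(x):=[\![x_0\ne0]\!]$, and let $\nu$ be the point mass at the zero configuration. A union bound gives $|\mu(f)-\nu(f)|\le2r^d\norm f_\infty\mu(h)$ for $f\in\C_r$. By Proposition~\ref{char} below, this crystal is a $\frac12$-sharp ground state.
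\end{example}

The following result explains the weight $r^d$ in Definition~\ref{def:norm}. It applies to every periodic ground state, and also to every nonperiodic one.

\begin{proposition}\label{optimal}
Let $h$ be local, and let $\nu$ be a ground state of $h$ whose support is not all of $\Omega$. There is $C>0$ such that, for every large $k$, some $g\in\C_{2k}$ with $\norm g_\infty\le Ck^{-d}$ has the property that $\nu$ is not a ground state of $h+g$.
\end{proposition}
\begin{proof}
Choose a pattern $P$ on a cube of side $s$ with $\nu$-probability zero, and let $k\ge s$. Sample a configuration from $\nu$, and overwrite it with a copy of $P$ at each point of an independent, uniformly random coset of $k\Z^d$. The resulting law $\mu$ is invariant. Since $h$ is local, $\mu(h)-\nu(h)\le C_1k^{-d}$ with $C_1>0$ independent of $k$. Let $f$ be the indicator of the event that $P$ occurs inside $[0,2k)^d$. Then $\mu(f)=1$ and $\nu(f)=0$, so $g:=-2C_1k^{-d}f$ satisfies $\mu(h+g)<\nu(h+g)$.
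\end{proof}

\subsection{Dual and metric characterizations}

We need the counterparts of the characterizations in \cite[Sections~3.3 and 3.4]{BBNT}; see also \cite{MM,BF} for the related theory of sharp minima. The proof is short because the optimal face is a single point.

\begin{proposition}\label{char}
Let $h\in\E$, $\nu\in\M$ and $\alpha>0$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\nu$ is an $\alpha$-sharp ground state of $h$.
\item $\nu$ is the only ground state of $h+g$ whenever $\norm g<\alpha$.
\item For all $\mu\in\M$, $r\ge1$ and $f\in\C_r$,
\begin{equation}\label{eb}
\alpha\,|\mu(f)-\nu(f)|\le r^d\norm f_\infty\big(\mu(h)-\nu(h)\big).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Since ground states exist, both (i) and (ii) say that $-h-g\notin N_\M(\mu)$ whenever $\mu\ne\nu$ and $\norm g<\alpha$. So they are equivalent.

Assume (ii), and take $0\ne f\in\C_r$ and $0<\beta<\alpha$. The functions $g:=\pm\beta f/(r^d\norm f_\infty)$ have norm at most $\beta$, so $\mu(h+g)\ge\nu(h+g)$ for both signs. Letting $\beta\uparrow\alpha$ gives \eqref{eb}.

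Assume (iii). By invariance, \eqref{eb} holds for every function of range $r$. Summing over a decomposition of $g\in\E$ and taking the infimum, we get $\alpha|\mu(g)-\nu(g)|\le\norm g(\mu(h)-\nu(h))$. If $\mu\ne\nu$, some local function separates the two measures, so $\mu(h)>\nu(h)$ by \eqref{eb}. For $\norm g<\alpha$ it follows that
\[
\mu(h+g)-\nu(h+g)\ge(1-\norm g/\alpha)\big(\mu(h)-\nu(h)\big)>0,
\]
which is (ii).
\end{proof}

\subsection{Sharpness from balanced towers}\label{towers}

In this subsection, $h$ is a local function with values in $\{0,1,2,\dots\}$, and
\[
X_h:=\{x\in\Omega:\ h(S^zx)=0\text{ for all }z\in\Z^d\}.
\]

\begin{definition}\label{def:tower}
Let $1\le r\le L$. A \emph{balanced tower} for $h$, of range $r$ and size $L$, consists of a nonempty set $\Pi\subset[0,L)^d$ and a nonempty set $A\subset\Omega$, determined by the coordinates in $[0,2L)^d$, such that:
\begin{enumerate}
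\item[(T1)] the sets $S^zA$, $z\in\Pi$, are pairwise disjoint;
\item[(T2)] for every $f\in\C_r$, the function $\sum_{z\in\Pi}f\circ S^z$ is constant on $A$;
\item[(T3)] if $h(S^yx)=0$ for all $y\in(-2L,2L)^d$, then $x\in\bigcup_{z\in\Pi}S^zA$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{tower}
Suppose that $X_h\neq\emptyset$ and that, for some $\lambda\geq1$ and every $r\ge1$, there is a balanced tower for $h$ of range $r$ and size at most $\lambda r$. Then $X_h$ carries a unique invariant probability measure $\nu$, and the following hold.
\begin{enumerate}[(i)]
\item $\nu$ is an $\alpha$-sharp ground state of $h$, with $\alpha:=\frac12(4\lambda)^{-d}$.
\item For each $r$ and $f\in\C_r$ there is $C_f$ such that, for every $x\in\Omega$ and every finite $\Lambda\subset\Z^d$,
\begin{equation}\label{sbc1}
\Big|\sum_{y\in\Lambda}f(S^yx)-\nu(f)|\Lambda|\Big|\le C_f\Big(|\partial\Lambda|+\sum_{y\in\Lambda}h(S^yx)\Big),
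\end{equation}
and, whenever $x'$ differs from some $x\in X_h$ at finitely many sites,
\begin{equation}\label{sbc2}
\Big|\sum_{y\in\Z^d}\big(f(S^yx')-f(S^yx)\big)\Big|\le C_f\sum_{y\in\Z^d}h(S^yx').
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $f\in\C_r$ and a tower of range $r$ and size $L\le\lambda r$. Write the constant in (T2) as $c|\Pi|$, so that $|c|\le\norm f_\infty$. Put $U:=\bigcup_{z\in\Pi}S^zA$ and $u_z:=\mathbf 1_A\cdot(f\circ S^z-c)$. By (T1) we have $\sum_zu_z\circ S^{-z}=(f-c)\mathbf 1_U$, and by (T2) we have $\sum_zu_z=0$. With $e:=(f-c)\mathbf 1_{\Omega\setminus U}$, this gives
\begin{equation}\label{cert}
f-c=\sum_{z\in\Pi}\big(u_z\circ S^{-z}-u_z\big)+e,\qquad |e|\le2\norm f_\infty\sum_{y\in(-2L,2L)^d}h\circ S^y ,
\end{equation}
where the inequality follows from (T3) because $h$ is integer-valued. Integrating against $\mu\in\M$ yields
\[
|\mu(f)-c|\le2(4\lambda r)^d\norm f_\infty\,\mu(h).
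\]
The nonempty compact invariant set $X_h$ carries an invariant probability measure $\nu$, and any such measure has $\nu(h)=0$ and hence $\nu(f)=c$. As $f$ is arbitrary, $\nu$ is unique. The last display is then \eqref{eb}, which proves (i).

For \eqref{sbc1}, evaluate \eqref{cert} at $S^yx$ and sum over $y\in\Lambda$. By \eqref{bd}, each term $u_z\circ S^{-z}-u_z$ contributes $O(|\partial\Lambda|)$, and each of the finitely many translates of $h$ contributes $\sum_{y\in\Lambda}h(S^yx)+O(|\partial\Lambda|)$. For \eqref{sbc2}, subtract \eqref{cert} at $S^yx$ from \eqref{cert} at $S^yx'$ and sum over $y\in\Z^d$. All functions involved are local, so the sums are finite and the terms containing $u_z$ cancel. Since $e$ vanishes on $X_h$, only $\sum_ye(S^yx')$ remains, and the bound in \eqref{cert} applies.
\end{proof}

When $f$ is the indicator of a pattern, \eqref{sbc1} and \eqref{sbc2} give the strict boundary conditions of \cite{M97,M99}, for local ground states and for local excitations respectively.

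\begin{remark}
Formula \eqref{cert} involves only the sites in one finite cube. So \eqref{eb} holds on the whole polytope of distributions on that cube whose marginals on translated subsets agree, and \eqref{cert} is a dual certificate for the corresponding linear program. Sharpness of polyhedra \cite[Section~3.1]{BBNT} gives some positive modulus for each range. The tower shows that this modulus is at least of order $r^{-d}$, which is what allows us to sum over all ranges.
\end{remark}

\section{Nonperiodic models with the sharpness property}\label{main}

\subsection{The tile set}\label{tiles}

A tile will be a triple $(I,J,v)$, made of a \emph{position} $(I,J)\in\Z_q^2$, where $\Z_q:=\Z/q\Z$, and a \emph{state} $v$. A $q\times q$ block of tiles will represent a single tile by writing $v$, $I$ and $J$ on three separate bands of rows and columns. The states allowed at a position are specified by its \emph{role}, and a block finds the role of the tile it represents by reading one of its own cells. To avoid circularity, we define roles and states first, with no reference to $q$.

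\paragraph{Signals, roles and states.}
A \emph{symbol} is an element of $\{0,1,2,3\}$. A \emph{word} is a list $(w^0;w^\sW,w^\sE,w^\sS,w^\sN)$ of five symbols. The first is its \emph{mark}, and the others are indexed by the four sides of a cell. A \emph{signal} is of one of three disjoint types. A \emph{long} signal is a word together with a bit. A \emph{short} signal is a symbol, and so is an \emph{outer} signal. A \emph{gate} is any set of quadruples $\delta=(\delta_\sW,\delta_\sE,\delta_\sS,\delta_\sN)$ of signals. Let $\gamma$ be the number of gates, and fix $\ell$ so large that
\[
(2\ell+1)\gamma+\big((2\ell+1)\gamma\big)^9\le2^\ell .
\]
A \emph{test} is either void or a pair $(k,b)\in\{1,\dots,\ell\}\times\{0,1\}$. A \emph{plain role} is a gate together with a test. A \emph{table role} is a $3\times3$ matrix of plain roles, and its gate and test are those of its $(1,1)$ entry. By the choice of $\ell$, we can fix an injective map $\xi\mapsto(\beta_1(\xi),\dots,\beta_\ell(\xi))$ from the set of all roles to $\{0,1\}^\ell$.

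\begin{definition}\label{def:state}
Consider a triple $v=(\xi,\xi^*,\delta)$ made of a role $\xi=\xi(v)$, a second role $\xi^*$ called the \emph{parent role}, and a quadruple of signals $\delta$. Let $e$ and $e'$ be the marks of $\delta_\sS$ and $\delta_\sW$, where the mark of a signal that is not long is $0$. We call $v$ a \emph{state} if:
\begin{enumerate}
\item[(V1)] $\delta$ belongs to the gate of $\xi$;
\item[(V2)] if $\xi$ has the test $(k,b)$ and $e\ne0$, then $\beta_k(\xi^*)=b$;
\item[(V3)] if $\xi$ is a table role and $e,e'\ne0$, then $\xi^*=\xi$ when $(e,e')=(1,1)$, and $\xi^*$ is the $(e,e')$ entry of $\xi$ otherwise.
\end{enumerate}
The finite set of states is denoted by $V$. The \emph{color} $c_s(v)$ of $v$ on the side $s$ is $\delta_s$ if this signal is outer, and is the pair $(\delta_s,\xi^*)$ otherwise.
\end{definition}

\paragraph{Lines and their words.}
Let $\Phi$ be the set of \emph{all} maps $V\to\{0,1\}^4$, and put
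\[
n:=|V|+|\Phi|+\ell+10,\qquad q:=3n .
\]
We call the elements of $[0,q)$, which we identify with $\Z_q$, \emph{lines}. Each line indexes both a column and a row of the square $[0,q)^2$, and the cell $(i,j)$ lies in column $i$ and row $j$. In increasing order, the lines are
\[
\text{three frame lines},\quad B_0,\quad\pi_0,\ \pi_0',\ \pi_1,\ \pi_2,\quad\tau_1,\dots,\tau_\ell,\quad B_1,\quad B_2,\quad\text{three frame lines}.
\]
The \emph{bands} $B_0,B_1,B_2$ are intervals. The band $B_0$ is identified with the disjoint union of $V$ and $\Phi$, and $|B_1|=|B_2|=n$.

The bands store the variables $x_0=v\in V$, $x_1=I\in\Z_q$ and $x_2=J\in\Z_q$, respectively. For a line $k$ and $x\in\Z_q$, put $\chi_k(x):=e$ if $x=k+(e-1)n$ in $\Z_q$ with $e\in\{1,2,3\}$, and $\chi_k(x):=0$ if there is no such $e$. The word $w_k(x_a)$ of a line $k\in B_a$ is defined by
\begin{align*}
w_u(v)&:=\big([\![u=v]\!];\,0,0,0,0\big)&&(u\in V),\\
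w_\varphi(v)&:=\big(0;\,\varphi(v)\big)&&(\varphi\in\Phi),\\
w_k(I)&:=\big(\chi_k(I);\,\chi_k(I),\chi_k(I+1),\chi_k(I),\chi_k(I)\big)&&(k\in B_1),\\
w_k(J)&:=\big(\chi_k(J);\,\chi_k(J),\chi_k(J),\chi_k(J),\chi_k(J+1)\big)&&(k\in B_2).
\end{align*}
These words have the following property:
\begin{equation}\label{onehot}
\text{for each $x_a$, exactly one line of $B_a$ has a nonzero mark, and this line and its mark determine $x_a$.}
\end{equation}
For a color $c$, define $\varphi_c\in\Phi$ by $\varphi_c(v):=\big([\![c_s(v)=c]\!]\big)_{s=\sW,\sE,\sS,\sN}$. The lines $\varphi_c$ and the lines of $B_1\cup B_2$ are called \emph{visible}. The remaining elements of $\Phi$ are there to make $B_0$ symmetric under permutations of $V$.

\paragraph{The gate of each cell.}
Number the edges crossed by a row from west to east, and those crossed by a column from south to north, by $0,\dots,q$. Thus the cell with coordinate $i$ along the row or column lies between edges $i$ and $i+1$. We impose the following conditions on the signals carried by these edges.
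\begin{enumerate}
\item[(G1)] Edges $0$ and $q$ are outer, edges $1,2,q-2,q-1$ are short, and the other edges are long. Consecutive long edges carry the same word. This word is zero if the line lies in no band.
\item[(G2)] On a row, edge $2$ carries the $\sW$-entry of the word on edge $3$. Edge $1$ carries the symbol of edge $2$ if the line is visible, and $0$ otherwise. Edge $0$ carries the symbol of edge $1$. The same holds for edges $q-3,q-2,q-1,q$, in place of $3,2,1,0$, with the $\sE$-entry. Columns obey the same rules with the $\sS$- and $\sN$-entries.
\item[(G3)] All bits are $0$, except on the rows $\pi_0,\pi_0',\pi_1,\pi_2$. On the row $\pi_a$, the bit changes across column $i\in[3,q-4]$ if and only if $i\in B_a$ and the column word has a nonzero mark. It equals $0$ on edge $3$ and $1$ on edge $q-3$. The row $\pi_0'$ obeys the rules of $\pi_0$ with these two end values exchanged.
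\item[(G4)] Let $i,j$ lie in the same band $B_a$. If the column word at the cell $(i,j)$ has a mark $e\ne0$, then there is a value $x_a$ for which $w_i(x_a)$ has mark $e$, and the row word is $w_j(x_a)$. Moreover, at each cell $(i,i)$ with $i\in B_a$, the row word equals the column word.
\end{enumerate}
Each of these requirements concerns the edges of one cell. A requirement on a single edge is attached to every cell containing that edge, except that the end values in (G3) are attached only to the cells in columns $2$ and $q-3$. Let $G(i,j)$ be the gate formed by all quadruples that meet the requirements attached to $(i,j)$.

\paragraph{The role of each cell.}
Let $\rho_0(i,j)$ be the plain role with gate $G(i,j)$ whose test is $(k,\beta_k(\xi(u)))$ if $(i,j)=(u,\tau_k)$ with $u\in V$, and is void otherwise. Set
\[
\rho(i,j):=\begin{cases}\Big(\rho_0\big(i+(e-1)n,\ j+(e'-1)n\big)\Big)_{e,e'=1}^3&\text{if }(i,j)\in B_1\times B_2,\\[1mm]\rho_0(i,j)&\text{otherwise,}\end{cases}
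\]
with arguments taken modulo $q$. In both cases, $\rho(i,j)$ has the gate and the test of $\rho_0(i,j)$.

\begin{definition}\label{def:T}
The tile set is
\[
T:=\{(I,J,v)\in\Z_q\times\Z_q\times V:\ \xi(v)=\rho(I,J)\}.
\]
The tile $(I,J,v)$ matches $(I',J',v')$ on its east if $(I',J')=(I+1,J)$ and $c_\sE(v)=c_\sW(v')$. It matches $(I',J',v')$ on its north if $(I',J')=(I,J+1)$ and $c_\sN(v)=c_\sS(v')$.
\end{definition}

The set $T$ is nonempty, because $\rho(0,0)$ is plain, has a void test, and accepts zero signals.

\subsection{Self-simulation}

A \emph{block} is a legal pattern on $[0,q)^2$ in which the tile at each cell $p$ has position $p$.

\begin{lemma}\label{sim}
There is a bijection $\sigma$ from $T$ onto the set of blocks with the following properties.
\begin{enumerate}[(i)]
\item In $\sigma(I,J,v)$, the row and the column $k\in B_a$ carry the word $w_k(x_a)$, where $(x_0,x_1,x_2)=(v,I,J)$, and every cell has the parent role $\rho(I,J)=\xi(v)$.
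\item The blocks $\sigma(t)$ and $\sigma(t')$ match along a side if and only if $t$ and $t'$ match along that side. Hence $\sigma$ maps legal patterns to legal patterns.
\item If $\mathbf t$ is a legal pattern on $\{0,1\}^2$, the restriction of $\sigma(\mathbf t)$ to $[0,q]^2$ depends only on the tile of $\mathbf t$ at the origin.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Consider a block. Adjacent cells agree on their common signal, so by (V1) the signals satisfy (G1)--(G4). No interior edge is outer, so all cells have the same parent role $\xi^*$.

Fix $a\in\{0,1,2\}$. The bit on the row $\pi_a$ changes at least once, so some column $i\in B_a$ has a nonzero mark. By (G4) and \eqref{onehot}, there is a single value $x_a$ such that every row $j\in B_a$ carries $w_j(x_a)$. By the diagonal condition in (G4), so does every column $j\in B_a$. All other signals are then fixed by (G1)--(G3). Conversely, by \eqref{onehot}, every triple $(v,I,J)\in V\times\Z_q\times\Z_q$ gives signals satisfying (G1)--(G4), and distinct triples give distinct signals.

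It remains to interpret (V2) and (V3). Exactly one cell $(i,j)\in B_1\times B_2$ has two nonzero marks $e,e'$, and it satisfies $(I,J)=(i+(e-1)n,\,j+(e'-1)n)$. If $(e,e')=(1,1)$, then (V3) reads $\xi^*=\rho(i,j)=\rho(I,J)$. Otherwise $(I,J)\notin B_1\times B_2$, and (V3) reads $\xi^*=\rho_0(I,J)=\rho(I,J)$. Condition (V2) is active exactly at the cells $(v,\tau_k)$, $1\le k\le\ell$, which together say that $\xi^*=\xi(v)$. Therefore blocks correspond bijectively to the triples with $\xi(v)=\rho(I,J)$, that is, to tiles.

(ii) Let $t=(I,J,v)$ and $t'=(I',J',v')$. Positions along the common side of two blocks always match, and the colors there are outer signals. The east side of $\sigma(t)$ shows $\chi_k(I+1)$ on the rows $k\in B_1$, $\chi_k(J)$ on the rows $k\in B_2$, $[\![c_\sE(v)=c]\!]$ on the rows $\varphi_c$, and $0$ elsewhere. On the same rows, the west side of $\sigma(t')$ shows $\chi_k(I')$, $\chi_k(J')$, $[\![c_\sW(v')=c]\!]$ and $0$. These agree exactly when $t$ matches $t'$ on its east. The vertical case is identical.

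(iii) Let $t=(I,J,v)$ be the tile at the origin. The parent roles in the other three blocks are $\rho(I+1,J)$, $\rho(I,J+1)$ and $\rho(I+1,J+1)$. In column $0$ of the east block, the column signals are zero, and by (G2) the row signals repeat the symbols on the east side of $\sigma(t)$. The same argument applies to row $0$ of the north block. At the cell $(0,0)$ of the north-east block, all signals are zero.
\end{proof}

\subsection{Exact tile counts}

The next theorem supplies the exact identities required in (T2).

\begin{theorem}\label{balance}
For every $s\in T$, the number of occurrences of $s$ in $\sigma^4(t)$ does not depend on $t\in T$.
\end{theorem}
\begin{proof}
For $f:T\to\R$, let $(Mf)(t)$ be the sum of $f$ over the tiles of $\sigma(t)$. We must show that $M^4f$ is constant. Let $K:=B_0\cup\{\pi_0,\pi_0'\}$. For a line $k$, put $\bar k:=*$ if $k\in K$, and $\bar k:=k$ otherwise. Define spaces of functions of $t=(I,J,v)\in T$ by
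\begin{align*}
\F_0&:=\{\text{constants}\},\\
\F_1&:=\{\text{functions of }(I,J)\},\\
\F_2&:=\F_1+\{\text{functions of }(\bar I,\bar J,v)\},\\
\F_3&:=\F_2+\{\text{functions of }(I,v)\}+\{\text{functions of }(J,v)\},\\
\F_4&:=\{\text{all functions}\}.
\end{align*}
We prove that $M\F_m\subset\F_{m-1}$ for $m=1,2,3,4$.

\medskip\noindent\textbf{Step 1: $M\F_1\subset\F_0$.} Every block contains each position exactly once.

\medskip\noindent\textbf{Step 2: $M\F_2\subset\F_1$.} Let $t=(I,J,v)$ and $t'=(I,J,v')$ be tiles, and call $(\bar\imath,\bar\jmath)$ the \emph{class} of the cell $(i,j)$. It suffices to show that, in each class, $\sigma(t)$ and $\sigma(t')$ contain the same multiset of states. Both blocks have the parent role $\rho(I,J)$.

Let $\psi$ be the permutation of $V$ that exchanges $v$ and $v'$. Since $\xi(v)=\xi(v')$, we have $\xi(\psi u)=\xi(u)$ for all $u\in V$. Extend $\psi$ to a permutation of the lines by $\psi\varphi:=\varphi\circ\psi$ for $\varphi\in\Phi$, and by the identity outside $B_0$. Then
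\begin{equation}\label{equi}
w_{\psi k}(\psi u)=w_k(u)\qquad(k\in B_0,\ u\in V).
\end{equation}
The map $(i,j)\mapsto(\psi i,\psi j)$ preserves classes, and it preserves each of the following three sets of cells.

\emph{Case 1: a line of $B_0$ meets one of the lines $0,1,q-2,q-1$.} Consider the cells $(i,k)$, $k\in B_0$, for a fixed $i\in\{0,1\}$; the other sides are treated in the same way. These cells lie in one class. The state at $(i,k)$ is determined by whether $k$ is visible and by the $\sW$-entry of its word, which is $0$ or $1$. By \eqref{equi}, the number of lines of $B_0$ with entry $1$ is the same for $v$ and $v'$. In both cases exactly one of them is visible, namely $\varphi_{c_\sW(v)}$ or $\varphi_{c_\sW(v')}$. So the two multisets of states agree.

\emph{Case 2: the cells $(i,\pi_0)$ and $(i,\pi_0')$ with $i\in B_0$.} All these cells have the same role and the class $(*,*)$. The bits on the rows $\pi_0$ and $\pi_0'$ are complementary. Hence the unordered pair of states in column $i$ depends only on the word of that column. By \eqref{equi}, the multiset of these words is the same for $v$ and $v'$.

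\emph{Case 3: all other cells.} We claim that the state of $\sigma(t)$ at $(i,j)$ equals the state of $\sigma(t')$ at $(\psi i,\psi j)$. The words agree by \eqref{equi}. So do the short and outer signals, because the visibility of a line of $B_0$ matters only in Case 1. The bits agree too. Indeed, on the rows $\pi_0,\pi_0'$ they do not depend on $v$ at columns outside the interval $B_0$. On the rows $\pi_1,\pi_2$ they do not depend on $v$ at all, and they vanish at the columns of $B_0$.

It remains to check that $\rho(\psi i,\psi j)=\rho(i,j)$. Cells with table roles are fixed by $\psi$. Outside Case 1, conditions (G1)--(G3) treat all lines of $B_0$ alike. In (G4) for the band $B_0$, a column in $\Phi$ must have mark $0$. A column $u\in V$ must have mark $0$ or $1$, and mark $1$ forces the row word $w_j(u)=w_{\psi j}(\psi u)$. Also, $\psi$ preserves the diagonal. Thus $G(\psi i,\psi j)=G(i,j)$. Finally, the tests agree because $\xi(\psi u)=\xi(u)$. This proves the claim and completes Step 2.

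\medskip\noindent\textbf{Step 3: $M\F_3\subset\F_2$.} By Step 2 and linearity, it is enough to consider $f=[\![I=k]\!]\,g(v)$ or $f=[\![J=k]\!]\,g(v)$, where $g:V\to\R$. If $k\notin K$, then $f\in\F_2$ and Step 2 applies. Let $k\in K$. Then $(Mf)(I,J,v)$ is the sum of $g$ over the states in the column, or the row, $k$ of $\sigma(I,J,v)$.

The signals along the line $k$ depend only on $v$, and so does the parent role $\xi(v)$. Where $k$ crosses a line outside $B_1\cup B_2$, the signals of that line also depend only on $v$. For the rows $\pi_1,\pi_2$ this holds because $K$ precedes $B_1$ and $B_2$, so their bits are still $0$. These cells therefore contribute a function of $v$.

The $n$ cells where $k$ crosses $B_1$ have the same role and the same signals along $k$. Their contribution thus depends only on $v$ and on the multiset $\{w_j(I):j\in B_1\}$. This multiset consists of
\[
(e;\,e,0,e,e),\qquad(0;\,0,e^+,0,0),\qquad\text{and $n-2$ zero words},
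\]
where $e$ and $e^+$ record which of the translates $B_1$, $B_1+n$, $B_1+2n$ contain $I$ and $I+1$. These translates are $B_1$, $B_2$ and the complement of $B_1\cup B_2$. For $I\in K$, both $I$ and $I+1$ lie in that complement. Hence the multiset depends only on $\bar I$, and the contribution is a function of $(\bar I,v)$. In the same way, the cells where $k$ crosses $B_2$ contribute a function of $(\bar J,v)$. So $Mf\in\F_2$.

\medskip\noindent\textbf{Step 4: $M\F_4\subset\F_3$.} The signals along any one row or column of $\sigma(I,J,v)$ depend on at most one of $v,I,J$. So the signals at a given cell are a function of one of the pairs $(I,J)$, $(I,v)$, $(J,v)$. Each of these pairs also determines the parent role $\rho(I,J)=\xi(v)$. Hence the tile at each cell is a function of one of the three pairs, and $Mf\in\F_3$ for every $f$.
\end{proof}

\subsection{Stability: the nearest-neighbor case}

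\begin{lemma}\label{Ttower}
For every $r\ge1$, the mismatch energy $h_T$ has a balanced tower of range $r$ and size $L\le q^6r$, with $\Pi=[0,L)^2$.
\end{lemma}
\begin{proof}
Let $k\ge0$ be minimal with $q^k\ge r$, and put $m:=k+5$ and $L:=q^m\le q^6r$. Let $A$ be the set of configurations that agree on $[0,2L)^2$ with $\sigma^m(\mathbf t)$ for some legal pattern $\mathbf t$ on $\{0,1\}^2$. Every block contains such patterns, so $A\neq\emptyset$.

(T1) Suppose that $x\in S^zA\cap S^{z'}A$ with $z,z'\in[0,L)^2$. We show by induction that $z\equiv z'\pmod{q^j}$ for $0\le j\le m$. Assume this for some $j<m$. In both descriptions of $x$, the square of side $q^j$ that contains the origin is then the same. Since $\sigma$ is injective, its content is $\sigma^j(t)$ for a unique tile $t$. The position of $t$ equals both $\lfloor z/q^j\rfloor$ and $\lfloor z'/q^j\rfloor$ modulo $q$. This gives the congruence for $j+1$, and finally $z=z'$.

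(T2) Let $f\in\C_r$. For a legal pattern $\mathbf s$ on $\{0,1\}^2$, consider the sum of $f$ over the windows $z+[0,r)^2$ of $\sigma^{k+1}(\mathbf s)$ with $z\in[0,q^{k+1})^2$. These windows lie in $[0,(q+1)q^k)^2$, whose content is the image under $\sigma^k$ of the restriction of $\sigma(\mathbf s)$ to $[0,q]^2$. By Lemma~\ref{sim}(iii), the sum equals $F(s)$, where $s$ is the tile of $\mathbf s$ at the origin and $F:T\to\R$ is a fixed function.

Now let $x\in A$ come from $\mathbf t$, and let $t$ be the tile of $\mathbf t$ at the origin. Apply the last observation to each $2\times2$ subpattern of the legal pattern $\sigma^4(\mathbf t)$ with lower-left corner in $[0,q^4)^2$. This shows that $\sum_{z\in\Pi}f(S^zx)$ is the sum of $F$ over the tiles of $\sigma^4(t)$. By Theorem~\ref{balance}, it does not depend on $t$.

(T3) In a legal pattern on $(-qR,qR)^2$, the positions define a grid of squares of side $q$. Index these squares by $\Z^2$ so that the one containing the origin has index $0$. Those with index in $(-R,R)^2$ lie inside the pattern, and are therefore blocks. By Lemma~\ref{sim}, they form the image of a legal pattern on $(-R,R)^2$. If $h_T(S^yx)=0$ for all $y\in(-2L,2L)^2$, we can apply this $m$ times, and we reach a legal pattern on $(-2,2)^2$. Its restriction to $\{0,1\}^2$ shows that $x\in S^zA$ for some $z\in\Pi$.
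\end{proof}

\begin{theorem}\label{T:nn}
The nearest-neighbor energy $h_T$ on $T^{\Z^2}$ has an $\alpha$-sharp ground state $\nu$, with $\alpha=1/(32q^{12})$. No configuration in the support of $\nu$ is invariant under a nonzero translation. The strict boundary conditions \eqref{sbc1} and \eqref{sbc2} hold for every pattern.
\end{theorem}
\begin{proof}
The patterns $\sigma^j(t)$ are legal and arbitrarily large, so $X_{h_T}\ne\emptyset$ by compactness. Lemma~\ref{Ttower} and Proposition~\ref{tower}, with $\lambda=q^6$, give the first and last assertions. Suppose that $S^yx=x$ for some $x\in X_{h_T}$ and $y\ne0$, and take a tower with $L>\norm y_\infty$. By (T3), some translate $x'$ of $x$ lies in $A$. Choose $z,z'\in[0,L)^2$ with $z-z'=y$. Then $S^zx'=S^{z'}x'$, which contradicts (T1).
\end{proof}

\subsection{Stability: the general case}

We now pass to an arbitrary alphabet, for example Ising spins, and to an arbitrary dimension $d\ge2$.

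\begin{theorem}\label{T:gen}
Let $d\ge2$ and $|\A|\ge2$. There are a local function $h$ on $\A^{\Z^d}$, a nonperiodic measure $\nu\in\M$ and $\alpha>0$ such that $\nu$ is an $\alpha$-sharp ground state of $h$. In particular, $\nu$ is the only ground state of $h+\sum_kg_k$ whenever \eqref{small} holds. Moreover, \eqref{sbc1} and \eqref{sbc2} hold for every pattern.
\end{theorem}
\begin{proof}
\textbf{Case 1: $d=2$.} Number the tiles $1,\dots,|T|$ and put $b:=|T|+6$. Let $\kappa(t)$ be the pattern on $[0,b)^2$ that equals $1$ on $\{0,1\}^2$ and at $(t+2,3)$, and $0$ elsewhere. In an array of such patterns, the $2\times2$ squares of ones, which we call \emph{markers}, occur exactly at the lower-left corners. Put $h(x):=0$ if the restriction of $x$ to $[-2b,2b]^2$ occurs in $\kappa(y)$ for some $y\in X_{h_T}$, and $h(x):=1$ otherwise. Clearly $X_h\ne\emptyset$.

Given $r$, take $m$ and $L$ as in Lemma~\ref{Ttower}. Let $A'$ consist of the configurations that agree on $[0,2bL)^2$ with $\kappa(\sigma^m(\mathbf t))$ for some legal $\mathbf t$ on $\{0,1\}^2$. We check that $A'$ and $\Pi':=[0,bL)^2$ form a balanced tower of range $r$ and size $bL$.

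If $x\in S^zA'\cap S^{z'}A'$ with $z,z'\in\Pi'$, the markers of $x$ in $[0,bL]^2$ give $z\equiv z'\pmod b$. After decoding $\kappa$, the argument for (T1) in Lemma~\ref{Ttower} gives $z=z'$. For (T2), let $f\in\C_r$. The function $y\mapsto\sum_{z\in[0,b)^2}f(S^z\kappa(y))$ depends only on the tiles of $y$ in $[0,r)^2$, so (T2) of Lemma~\ref{Ttower} applies to it.

For (T3), suppose that $h(S^yx)=0$ for all $y\in(-2bL,2bL)^2$. In each window $y+[-2b,2b]^2$, the markers determine a coset of $b\Z^2$. Neighboring windows share a marker,, so all these cosets coincide. Any two adjacent squares of the resulting grid inside $(-2bL,2bL)^2$ lie in a common window, and hence encode matching tiles. Decoding gives a legal pattern on $(-2L,2L)^2$, and the argument for (T3) in Lemma~\ref{Ttower} applies.

\medskip\noindent\textbf{Case 2: $d\ge3$.} Write $\hat x$ for the restriction of $x$ to $\Z^2\times\{0\}$, and $\mathbf e_1,\dots,\mathbf e_d$ for the canonical basis. With $h_2$ the energy of Case 1, put
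\[
h(x):=h_2(\hat x)+\sum_{j=3}^d[\![x_0\ne x_{\mathbf e_j}]\!].
\]
Constant extensions of elements of $X_{h_2}$ belong to $X_h$. Let $A''$ consist of the configurations $x$ with $\hat x\in A'$ that are constant in the directions $3,\dots,d$ on $[0,2bL)^d$, and let $\Pi'':=\Pi'\times\{0\}$. Property (T1) follows from Case 1. So does (T2), because on $A''$ each window $z+[0,r)^d$ with $z\in\Pi''$ is the constant extension of a planar window. Finally, if $h(S^yx)=0$ for all $y\in(-2bL,2bL)^d$, then $x$ is constant in the directions $3,\dots,d$ on this cube, and (T3) follows from Case 1 as well.

\medskip
In both cases, Propositions~\ref{tower} and \ref{char} apply with $\lambda=bq^6$. By (T1) and (T3), the orbit of any $x\in X_h$ has at least $(bL)^2$ elements. Since $L$ is unbounded, $\nu$ is nonperiodic.
\end{proof}

\begin{corollary}\label{contreras}
Let $d\ge2$, $|\A|\ge2$ and $\vartheta\in(0,1)$. There is a nonempty open set of Lipschitz functions on $\A^{\Z^d}$ that all have the same unique ground state, and this ground state is nonperiodic. In particular, the Lipschitz functions that have a ground state carried by a periodic orbit are not dense.
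\end{corollary}
\begin{proof}
The local function $h$ of Theorem~\ref{T:gen} is Lipschitz. By Fact~\ref{lip}, every $g$ of sufficiently small Lipschitz norm satisfies $\norm g<\alpha$.
\end{proof}

Since $\vartheta$ is arbitrary, the corollary covers every H\"older exponent. It also holds for maximizing measures, after changing signs.

Finally, the single-projection property of \cite[Section~4.2]{BBNT} holds for our models. Let $\mathcal H$ be the space $\ell^2$ indexed by all patterns $P$ on the cubes $[0,r)^d$, $r=r(P)\ge1$. Define $\mathbf m(\mu):=\big(r(P)^{-d-1}\mu[P]\big)_P$, where $\mu[P]$ is the frequency of $P$. The map $\mathbf m$ is affine and continuous, so $\mathcal K:=\mathbf m(\M)$ is convex and compact. Since $h$ is local, there is $a\in\mathcal H$ with $\ang{a,\mathbf m(\mu)}=\mu(h)$ for all $\mu\in\M$.

\begin{corollary}\label{spp}
Let $h,\nu,\alpha$ be as in Theorem~\ref{T:gen}. For every $u\in\mathcal H$ and every $\theta\ge2\norm{u-\mathbf m(\nu)}_{\mathcal H}/\alpha$, the projection of $u-\theta a$ onto $\mathcal K$ is exactly $\mathbf m(\nu)$.
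\end{corollary}
\begin{proof}
Recall that $\nu(h)=0$. Applying \eqref{eb} to functions with values $\pm1$ gives $\sum_{r(P)=r}|\mu[P]-\nu[P]|\le r^d\mu(h)/\alpha$. As $\sum_rr^{-2}<4$, we obtain $\norm{\mathbf m(\mu)-\mathbf m(\nu)}_{\mathcal H}\le2\mu(h)/\alpha$. Therefore, for all $\mu\in\M$,
\[
\ang{u-\theta a-\mathbf m(\nu),\ \mathbf m(\mu)-\mathbf m(\nu)}\le\big(2\norm{u-\mathbf m(\nu)}_{\mathcal H}/\alpha-\theta\big)\mu(h)\le0 .
\]
This inequality characterizes the projection.
\end{proof}

\section{Conclusions and open questions}\label{concl}

In dimension at least two, the set of invariant measures has sharp corners at nonperiodic measures, exposed by finite-range energies. These ground states tolerate perturbations of the same order $r^{-d}$ as a crystal. The following questions are not answered by our construction.
\begin{enumerate}
\item Our results concern zero temperature only. Does $h_T$, or another energy with balanced towers, have nonperiodic Gibbs states at low positive temperature?
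\item The tile set $T$ is explicit but enormous, and the modulus $\alpha$ is correspondingly small. How few tiles can produce a sharp nonperiodic ground state?
\item For $d\ge3$, the configurations of Theorem~\ref{T:gen} are constant in $d-2$ directions. Does Theorem~\ref{balance} have a version for cubic tiles, giving sharp ground states with no period at all in $\Z^3$?
\item By (T2), all pattern frequencies of our ground states are rational. Can a finite-range energy have a sharp ground state with an irrational frequency, as in the Penrose tilings?
\end{enumerate}

\end{document}
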